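\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\ta}{\mathtt a}
\newcommand{\tn}{\mathtt n}
\newcommand{\tp}{\mathtt p}
\newcommand{\tv}{\mathtt v}
\newcommand{\tT}{\mathtt T}
\newcommand{\eps}{\varepsilon}

\title[Sudakov's lemma for disjoint affine subspaces]{The sharp form of Sudakov's lemma for disjoint affine subspaces}
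\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Borel family of disjoint affine subspaces of codimension $q$ in $\R^d$, we determine how singular the conditional probabilities of an absolutely continuous measure can be. By the examples of Larman and of Alberti, Kirchheim and Preiss, on disjoint segments in $\R^3$ they can be Dirac masses, contrary to a lemma in Sudakov's work on the Monge problem.

We prove that the critical dimension is $q(q+1)/2$:
\begin{itemize}
\item if $q<d\le q(q+1)/2$, then through almost every point of $\R^d$ one can draw an affine subspace of codimension $q$ in such a way that the subspaces of distinct points are disjoint;
\item if $s:=d-q(q+1)/2>0$, then the conditional probabilities are always absolutely continuous w.r.t.\ $\HH^s$, and this exponent is optimal.
\end{itemize}
In particular, Dirac masses occur on subspaces of dimension about $d-\sqrt{2d}$, while products of the known examples reach dimension $d/3$.

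The construction combines a Baire category argument with a family of subspaces, defined by alternating matrices, in which incidence is a single scalar equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{S_intro}

Let $\mu\ll\LL^d$ be a probability measure on $\R^d$, and consider its disintegration w.r.t.\ a measurable partition into flat $k$-dimensional cells, $k\ge1$. If the cells are parallel, the conditional probabilities are absolutely continuous w.r.t.\ $\HH^k$ by Fubini's theorem. In his work on the Monge problem, Sudakov \cite{Sud} asserted that the same holds without any assumption on the directions of the cells. The consequence needed to construct a transport map is that the conditional probabilities have no atoms.

Already for $k=1$, $d=3$ this consequence is false. Larman \cite{Lar} found a compact union of disjoint segments in $\R^3$ whose end points have positive measure. Alberti, Kirchheim and Preiss constructed disjoint open segments and a set of full measure in a cube which is covered by them and meets each of them exactly once, see \cite{AKP}. Cartesian products of this example give Dirac conditional probabilities whenever $k\le d/3$.

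The positive results rely on additional structure: see \cite{Car,BD} for the partitions generated by optimal transportation, \cite{CD} for the faces of a convex function and \cite{DeP} for Lipschitz fields of subspaces. If instead disjointness is dropped, there is no restriction on $k<d$, since Falconer \cite{Fal} constructed a negligible set containing a punctured hyperplane through every point. Disjoint families of subspaces whose union has small Hausdorff dimension are studied in \cite{CGKKZ}.

These results leave open in which dimensions disjointness alone rules out atoms, and how much regularity it forces. A natural guess is that the threshold is $k=d/2$, the dimension from which two generic $k$-dimensional subspaces meet. In this paper we answer both questions for families of disjoint affine subspaces, and we show that the threshold is much higher. We are not aware of earlier examples with $k>d/3$.

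To state the result we need two definitions. An \emph{affine partition of codimension at most $q$} consists of a Borel set $Z\subset\R^d$ and a Borel map $z\mapsto P_z$ from $Z$ to the affine subspaces of $\R^d$ such that, for all $z,z'\in Z$,
\begin{equation}
\label{E_partition}
z\in P_z,\qquad \dim P_z\ge d-q,\qquad P_z\cap P_{z'}\ne\emptyset\ \Longrightarrow\ P_z=P_{z'}.
\end{equation}
It has \emph{codimension $q$} if $\dim P_z=d-q$ for all $z$. Its cells are the sets $Z\cap P_z$; we do not require $Z$ to contain the whole of $P_z$.

If $\mu$ is a probability measure concentrated on $Z$ and $m$ is its image under $z\mapsto P_z$, the \emph{conditional probabilities} $\mu_P$ are defined by the disintegration
\begin{equation}
\label{E_disint}
\mu=\int\mu_P\,m(dP),\qquad \mu_P\big(\{z\in Z:P_z=P\}\big)=1\quad\text{for $m$-a.e. }P.
\end{equation}

\begin{theorem}
\label{T_main}
Let $1\le q<d$ and set
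\[
s:=d-\frac{q(q+1)}2 .
\]
\begin{enumerate}
\item\label{Point_dirac} If $s\le0$, there are a Borel set $E\subset\R^d$ with $\LL^d(\R^d\setminus E)=0$ and a Borel map $E\ni z\mapsto P_z$ into the affine subspaces of dimension $d-q$ such that
\[
z\in P_z,\qquad P_z\cap P_{z'}=\emptyset\quad\text{for all distinct }z,z'\in E.
\]
For this partition, the conditional probabilities of every probability measure $\mu\ll\LL^d$ are Dirac masses.
\item\label{Point_regular} If $s>0$, then for every affine partition of codimension at most $q$ and every probability measure $\mu\ll\LL^d$ concentrated on $Z$,
\[
\mu_P\ll\HH^s\qquad\text{for $m$-a.e. }P.
\]
In particular these measures have no atoms.
\item\label{Point_sharp} If $s>0$, there is an affine partition of codimension $q$ with $\LL^d(\R^d\setminus Z)=0$ for which the conditional probabilities of every probability measure $\mu\ll\LL^d$ are concentrated on affine subspaces of dimension $s$.
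\end{enumerate}
\end{theorem}

Here $\mu_P\ll\HH^s$ means that $\mu_P$ vanishes on $\HH^s$-negligible Borel sets. In terms of $k=d-q\ge1$, atoms can occur if and only if
\begin{equation}
\label{E_threshold}
k\le\binom q2 .
\end{equation}

Let us look at the first values of $q$. For $q=1$ disjoint hyperplanes are parallel, and $s=d-1$ as in Fubini's theorem. For $q=2$ atoms occur only on lines in $\R^3$, and in higher dimension the conditional probabilities lose at most one dimension. For $q=3$ we obtain planes in $\R^5$ and $3$-dimensional subspaces in $\R^6$. For $q=4$ we obtain $6$-dimensional subspaces in $\R^{10}$, although two generic subspaces of this dimension have a plane in common.

The same threshold decides whether a transference plan which moves mass inside the subspaces can be replaced by a map.

\begin{corollary}
\label{C_maps}
For $1\le q<d$ the following are equivalent:
\begin{enumerate}
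\item $d>q(q+1)/2$;
\item for every affine partition of codimension $q$ and every probability measure $\pi$ on $\{(z,z'):z\in Z,\ z'\in P_z\}$ with marginals $\mu\ll\LL^d$ and $\nu$, there is a Borel map $\tT$ such that $\tT_\sharp\mu=\nu$ and $\tT(z)\in P_z$ for $\mu$-a.e.\ $z$.
\end{enumerate}
\end{corollary}

We also obtain a higher dimensional version of Larman's set, and the corresponding threshold in projective space.

\begin{corollary}
\label{C_geometric}
Let $1\le k<d$.
\begin{enumerate}
\item\label{Point_simplices} If $k\le\binom{d-k}2$, there is a family of pairwise disjoint closed $k$-dimensional simplices in $\R^d$ whose union is compact and whose vertices form a compact set of positive Lebesgue measure.
\item\label{Point_projective} One can assign to almost every point of $\mathbb{RP}^d$ a $k$-dimensional projective subspace containing it, with distinct points receiving disjoint subspaces, if and only if $2k<d$.
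\end{enumerate}
\end{corollary}

\begin{remark}
\label{R_bounded}
The partitions in \cite{Sud} are made of relatively open cells whose affine spans may meet outside the cells. Point \eqref{Point_dirac} gives counterexamples in this larger class in the whole range \eqref{E_threshold}: take the open unit disc of $P_z$ centered at $z$. Point \eqref{Point_regular}, on the other hand, is proved only when the affine spans are disjoint, as in \eqref{E_partition}. For $q\ge2$ and $k>\binom q2$ we do not know whether atoms can occur on disjoint bounded cells with intersecting spans.
\end{remark}

\subsection{Outline of the approach}
\label{Ss_approach}

The starting point of both halves of the theorem is that the directions of two disjoint affine subspaces do not span $\R^d$.

For the regularity, fix one subspace of the family and slice $\R^d$ by its translates. In each slice the dimension of the ambient space drops by at most $q$, and the traces of the subspaces have codimension at most $q-1$. After $q$ steps the traces fill the slice, and at most $q+(q-1)+\dots+1$ dimensions have been used. An induction of the same kind is classical in complexity theory, where it bounds the depth of a decision tree by the square of the certificate complexity; see \cite{ZS} for affine subspaces over $\mathbb F_2$.

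Say that a Borel set is \emph{$s$-thin} if it meets every $s$-dimensional affine subspace in an $\HH^s$-negligible set. The slicing argument gives the following statement, which needs no measurability of $z\mapsto P_z$.

\begin{theorem}
\label{T_thin}
Let $q\ge0$ and $s\ge1$ be integers with $d\ge s+q(q+1)/2$. Let $E\subset\R^d$ be a Borel set and let $\{P_z\}_{z\in E}$ be affine subspaces satisfying \eqref{E_partition}. If $E\cap P_z$ is $s$-thin for every $z\in E$, then $\LL^d(E)=0$.
\end{theorem}

For the construction we need a large supply of subspaces, no two of which are transversal. Let $\Alt(q)$ be the space of real alternating $q\times q$ matrices and set
\[
X:=\Alt(q)\times\R^q,\qquad \dim X=\frac{q(q+1)}2 .
\]
To a point $z\in X$ and a vector $a\in\R^q$ we associate the affine subspace of codimension $q$
\begin{equation}
\label{E_planes}
P(z,a):=z+\big\{(M,Ma):M\in\Alt(q)\big\}.
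\end{equation}
Since $M(a-a')$ is orthogonal to $a-a'$, two such subspaces can meet only if their parameters satisfy a scalar equation. The linear maps $M\mapsto Ma$ form the extremal example in the theory of primitive spaces of matrices of bounded rank \cite{Atk,dSP}; no result of that theory is needed here.

\begin{theorem}
\label{T_field}
Let $q\ge2$. There are a bounded Borel map $\ta=(\ta_1,\dots,\ta_q):X\to\R^q$ and a conegligible Borel set $E\subset X$ such that, for all distinct $z,z'\in E$,
\begin{enumerate}
\item\label{Point_field_disjoint} $P(z,\ta(z))\cap P(z',\ta(z'))=\emptyset$;
\item\label{Point_field_injective} $\ta_1(z)\ne\ta_1(z')$.
\end{enumerate}
\end{theorem}

We show that a typical field $\ta$, in the sense of Baire category, has these properties. Category arguments were used for Besicovitch sets in \cite{Kor} and for Nikodym sets in \cite{CCHK}; the new difficulty is disjointness. We have to separate the subspaces based in a ball $B$ from those based in another ball $B'$, after a small perturbation of the field and the removal of a small set of base points. This is done by applying the theorem of Nikodym and Falconer twice.

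First we use it in $\R^2$ and perturb the field on $B'$, so that the subspaces based in $B'$ miss most \emph{points} of $B$. This property is stable, so we may assume that the field takes finitely many values on $B'$. Then, for each of these values $b$, we project $X$ onto $\R^q$ along $P(0,b)$. The subspaces with parameter $b$ become points, and each of the others is mapped into a hyperplane whose normal we are free to perturb. A Nikodym set in $\R^q$ allows these hyperplanes to avoid almost all of those points.

\subsection{Structure of the paper}
\label{Ss_structure}

Section \ref{S_notation} fixes the notation. In Section \ref{S_slicing} we prove Theorem \ref{T_thin} and translate it into a statement on conditional probabilities, Proposition \ref{P_conditional}.

Section \ref{S_alternating} contains the linear algebra of the subspaces \eqref{E_planes}. In Section \ref{S_construction} we perform the two perturbations (Lemmas \ref{L_first} and \ref{L_second}), combine them in Proposition \ref{P_dense} and deduce Theorem \ref{T_field}.

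Theorem \ref{T_main} and its corollaries are proved in Section \ref{S_proof}. Appendix \ref{A_tools} recalls the results we use on measurable selections and Nikodym sets.

\section{General notation}
\label{S_notation}

\subsection{Affine subspaces}

The \emph{direction} of an affine subspace $P$ is the linear space $P-P$. The affine subspaces of $\R^d$ form a Polish space, the disjoint union of the affine Grassmannians of dimensions $0,\dots,d$. We write $e_1,\dots,e_q$ for the canonical basis of $\R^q$ and $B(x,r)$ for an open ball.

Points of $X$ are written $z=(M,y)$, with $M^{\mathsf T}=-M$ and $y\in\R^q$. We identify $X$ with a Euclidean space by means of the coordinates $M_{ij}$, $i<j$, and $y_i$.

\subsection{Measures and disintegrations}

We denote by $\LL^d$ the Lebesgue measure on $\R^d$, by $\LL$ the one on $X$, and by $\HH^s$ the Hausdorff measure. Unless another measure is specified, \emph{negligible} refers to the Lebesgue measure. The inverse image of a negligible set under a surjective linear map is negligible.

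The image of a measure $\mu$ under a map $\tT$ is $\tT_\sharp\mu$. Since the quotient map $z\mapsto P_z$ is Borel and takes values in a Polish space, the disintegration \eqref{E_disint} exists, it is unique $m$-a.e., and $P\mapsto\mu_P$ can be chosen Borel \cite[17.35]{Kec}.

\section{Regularity of the disintegration by slicing}
\label{S_slicing}

In this section we prove the regularity half of Theorem \ref{T_main}. Disjointness enters through the following lemma.

\begin{lemma}
\label{L_slice}
Let $P,P_0\subset\R^d$ be affine subspaces which are either equal or disjoint, and assume $\dim P\ge d-q$ with $q\ge1$. If a translate $S$ of $P_0$ meets $P$, then $P\cap S$ has codimension at most $q-1$ in $S$.
\end{lemma}

\begin{proof}
If $P=P_0$, then $S=P$ and the codimension is $0$. Otherwise let $V,V_0$ be the directions of $P,P_0$. Two affine subspaces whose directions span $\R^d$ have a common point, hence $\dim(V+V_0)\le d-1$. The direction of $P\cap S$ is $V\cap V_0$, and
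\[
\dim V_0-\dim(V\cap V_0)=\dim(V+V_0)-\dim V\le(d-1)-(d-q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_thin}]
We fix $s$ and argue by induction on $q$, for all admissible $d$ at once. We may assume that $E$ contains a point $z_0$.

If $q=0$, then $P_{z_0}=\R^d$, so that $E$ is $s$-thin. As $s\le d$, Fubini's theorem gives $\LL^d(E)=0$.

Let $q\ge1$, and let $S$ be any translate of $P_{z_0}$. Its dimension $d'$ satisfies
\[
d'\ge d-q\ge s+\frac{(q-1)q}2 .
\]
For $z\in E\cap S$ the subspace $P_z\cap S$ contains $z$, and by Lemma \ref{L_slice} it has codimension at most $q-1$ in $S$. Any two of these subspaces are equal or disjoint, and each of them meets the Borel set $E\cap S$ in an $s$-thin set. The induction hypothesis, applied in $S\simeq\R^{d'}$, yields $\HH^{d'}(E\cap S)=0$. This holds for every translate $S$, and we conclude by Fubini's theorem.
\end{proof}

To pass to conditional probabilities we select thin sets in a measurable way. Let $\mathcal K$ be the Polish space of nonempty compact subsets of $\R^d$ with the Hausdorff distance.

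\begin{lemma}
\label{L_thin_Borel}
The $s$-thin compact sets form a $G_\delta$ subset $\mathcal K_s$ of $\mathcal K$.
\end{lemma}

\begin{proof}
It suffices to show that, for every $c>0$, the set of $K\in\mathcal K$ such that $\HH^s(K\cap Q)\ge c$ for some $s$-dimensional affine subspace $Q$ is closed. Let $K_n\to K$ with $\HH^s(K_n\cap Q_n)\ge c$, and choose isometries $\iota_n:\R^s\to Q_n$ with $\iota_n(0)\in K_n$. Up to a subsequence, $\iota_n$ converges locally uniformly to an affine isometric embedding $\iota$. The sets $\iota_n^{-1}(K_n)$ lie in a fixed ball and have measure at least $c$. Hence the points belonging to infinitely many of them form a set of measure at least $c$, and this set is contained in $\iota^{-1}(K)$.
\end{proof}

\begin{proposition}
\label{P_conditional}
Let $s=d-q(q+1)/2\ge1$. Consider an affine partition of codimension at most $q$ and a probability measure $\mu\ll\LL^d$ concentrated on $Z$. Then, for $m$-a.e.\ $P$, the measure $\mu_P$ vanishes on all $s$-thin Borel sets.
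\end{proposition}

\begin{proof}
By inner regularity it is enough to consider compact thin sets. The function
\[
(P,K)\mapsto\mu_P(K)=\lim_{n\to\infty}\int\big(1-n\,\mathrm{dist}(z,K)\big)^+\mu_P(dz)
\]
is Borel, because each integral is Borel in $P$ and continuous in $K$. Thus
\[
\Sigma:=\big\{(P,K):K\in\mathcal K_s,\ \mu_P(K)>0\big\}
\]
is Borel. Assume that its projection on the first factor is not $m$-negligible. By Theorem \ref{T_selection} there are a Borel set $D$ with $m(D)>0$ and a Borel map $D\ni P\mapsto K(P)$ whose graph lies in $\Sigma$. The Borel set
\[
E:=\big\{z\in Z:P_z\in D,\ z\in K(P_z)\big\}
\]
satisfies, by \eqref{E_disint},
\[
\mu(E)=\int_D\mu_P(K(P))\,m(dP)>0 .
\]
On the other hand, if $z\in E$ and $z'\in E\cap P_z$, then $P_{z'}=P_z$ by \eqref{E_partition}. Hence $E\cap P_z\subset K(P_z)$ is $s$-thin. Theorem \ref{T_thin} gives $\LL^d(E)=0$, which contradicts $\mu\ll\LL^d$.
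\end{proof}

\section{Affine subspaces defined by alternating matrices}
\label{S_alternating}

In this section and in the next one $q\ge2$ is fixed. For $a\in\R^q$ consider the surjective linear map
\[
\tp_a:X\to\R^q,\qquad \tp_a(M,y):=y-Ma .
\]
The subspaces \eqref{E_planes} are its fibers: $P(z,a)=z+\ker\tp_a$.

\subsection{The incidence equation}

Define
\begin{equation}
\label{E_F}
F(z,a,z',a'):=\tp_{a'}(z-z')\cdot(a-a').
\end{equation}

\begin{lemma}
\label{L_incidence}
If $F(z,a,z',a')\ne0$, then $P(z,a)\cap P(z',a')=\emptyset$.
\end{lemma}

\begin{proof}
Let $w$ be a common point. Then $\tp_{a'}(w-z')=0$ and $z-w=(M,Ma)$ for some $M\in\Alt(q)$. Therefore
\[
\tp_{a'}(z-z')=\tp_{a'}(z-w)=M(a-a'),
\]
and this vector is orthogonal to $a-a'$ because $M$ is alternating.
\end{proof}

\subsection{Planar projections and admissible pairs}

For $i\ne j$ and $b\in\R^q$ consider the surjective linear map
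\[
L^{ij}_b:X\to\R^2,\qquad L^{ij}_b(M,y):=\big(M_{ij},(y-Mb)_i\big).
\]
It describes the effect of a perturbation of $b$ in the direction $e_j$: for $\lambda\in\R$ and $z\in X$,
\begin{equation}
\label{E_planar}
\big(\tp_{b+\lambda e_j}z\big)_i=L^{ij}_b z\cdot(-\lambda,1).
\end{equation}

\begin{definition}
\label{D_admissible}
A pair $(B,B')$ of balls in $X$ with rational centers and radii is \emph{admissible} if there are $i\ne j$ such that
\[
L^{ij}_b(B)\cap L^{ij}_b(B')=\emptyset\qquad\text{for all }|b|\le1 .
\]
\end{definition}

There are countably many admissible pairs, and the two balls of an admissible pair are disjoint.

\begin{lemma}
\label{L_admissible}
If $z\ne z'$, there is an admissible pair $(B,B')$ with $z\in B$ and $z'\in B'$.
\end{lemma}

\begin{proof}
Write $z-z'=(M,y)$. If $M\ne0$, choose $i\ne j$ with $M_{ij}\ne0$. If $M=0$, choose $i$ with $y_i\ne0$ and any $j\ne i$. In both cases $|L^{ij}_b(z-z')|$ is bounded below by a positive constant independent of $b$. The maps $L^{ij}_b$, $|b|\le1$, are uniformly Lipschitz, so any sufficiently small rational balls containing $z$ and $z'$ form an admissible pair.
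\end{proof}

\section{Construction of a field of disjoint subspaces}
\label{S_construction}

Let $\FF$ be the space of Borel maps $\ta:X\to\R^q$ with $|\ta|\le1$, modulo equality a.e., with the complete distance
\[
\mathtt d(\ta,\ta'):=\int_X|\ta(z)-\ta'(z)|\,e^{-|z|^2}\,\LL(dz).
\]
Its elements will be called \emph{fields}, and vectors $|b|\le1$ are identified with constant fields. A field is \emph{simple} if it takes finitely many values, all of them in the open unit ball. Simple fields are dense in $\FF$.

\subsection{Separation outside small sets}

\begin{definition}
\label{D_separation}
Let $G$ be a continuous function on $(X\times\R^q)^2$ with values in a Euclidean space, let $E,E'\subset X$ be bounded Borel sets and let $\eps>0$. We denote by $\UU(G,E,E',\eps)$ the set of pairs $(\ta,\ta')\in\FF\times\FF$ for which there are Borel sets $K\subset E$, $K'\subset E'$ and $\eta>0$ such that
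\begin{gather}
\label{E_small}
\LL(E\setminus K)+\LL(E'\setminus K')<\eps,\\
\label{E_gap}
\big|G(z,\ta(z),z',\ta'(z'))\big|\ge\eta\qquad\text{for all }z\in K,\ z'\in K'.
\end{gather}
We call $K,K'$ \emph{separating sets} for $(\ta,\ta')$.
\end{definition}

Membership in this set does not depend on the representatives of $\ta$ and $\ta'$. Note that \eqref{E_gap} is required for all pairs in a product set, and not only for almost all pairs.

\begin{lemma}
\label{L_open}
The following holds.
\begin{enumerate}
\item\label{Point_open} The set $\UU(G,E,E',\eps)$ is open in $\FF\times\FF$.
\item\label{Point_Lusin} If there is a negligible set $N\subset X$ such that $G(z,\ta(z),z',\ta'(z'))\ne0$ for all $z\in E\setminus N$ and $z'\in E'\setminus N$, then $(\ta,\ta')\in\UU(G,E,E',\eps)$ for every $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Point \eqref{Point_open}.} Let $K,K',\eta$ be as in the definition for $(\ta,\ta')$. The function $G$ is uniformly continuous on bounded sets. Hence there is $\delta>0$ such that, for any $\tilde\ta,\tilde\ta'\in\FF$, inequality \eqref{E_gap} holds for $(\tilde\ta,\tilde\ta')$ with constant $\eta/2$ on the sets
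\[
K\cap\{|\tilde\ta-\ta|\le\delta\},\qquad K'\cap\{|\tilde\ta'-\ta'|\le\delta\}.
\]
By Chebyshev's inequality these sets still satisfy \eqref{E_small} when $(\tilde\ta,\tilde\ta')$ is close enough to $(\ta,\ta')$.

\emph{Point \eqref{Point_Lusin}.} By Lusin's theorem there are compact sets $K\subset E\setminus N$ and $K'\subset E'\setminus N$ satisfying \eqref{E_small} on which $\ta$ and $\ta'$, respectively, are continuous. The left-hand side of \eqref{E_gap} is then continuous and positive on the compact set $K\times K'$.
\end{proof}

\subsection{Separation of subspaces from base points}

Set
\[
G_1(z,a,z',a'):=\tp_{a'}(z-z').
\]
This function does not depend on $a$, and it vanishes exactly when $z\in P(z',a')$.

\begin{lemma}
\label{L_first}
For every admissible pair $(B,B')$ and every $\eps>0$, the set
\[
\big\{\ta'\in\FF:(0,\ta')\in\UU(G_1,B,B',\eps)\big\}
\]
is open and dense in $\FF$.
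\end{lemma}

\begin{proof}
By Lemma \ref{L_open} the set is open, so it remains to approximate a simple field $\ta'$. Let $b_1,\dots,b_H$ be its values and let $0<\delta<1-\max_h|b_h|$. Take $i,j$ as in Definition \ref{D_admissible} and put $L_h:=L^{ij}_{b_h}$.

Apply Lemma \ref{L_Nikodym} in $\R^2$ to the open set $O=\{(n_1,n_2):|n_1|<\delta n_2\}$. We obtain a negligible set $N\subset\R^2$ and a Borel map $\tn=(\tn_1,\tn_2):\R^2\to O$. With $\lambda:=-\tn_1/\tn_2$, define
\[
\tilde\ta'(z'):=b_h+\lambda(L_hz')\,e_j\qquad\text{if }\ta'(z')=b_h .
\]
Then $\tilde\ta'\in\FF$ and $|\tilde\ta'-\ta'|<\delta$.

The set $\tilde N:=\bigcup_hL_h^{-1}(N)$ is negligible. Let $z\in B\setminus\tilde N$ and $z'\in B'\setminus\tilde N$, with $\ta'(z')=b_h$. The points $x:=L_hz$ and $x':=L_hz'$ lie outside $N$, and they are distinct because $(B,B')$ is admissible. By \eqref{E_planar} and \eqref{E_Nikodym},
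\[
\big(\tp_{\tilde\ta'(z')}(z-z')\big)_i=(x-x')\cdot(-\lambda(x'),1)=\frac{(x-x')\cdot\tn(x')}{\tn_2(x')}\ne0 .
\]
By Point \eqref{Point_Lusin} of Lemma \ref{L_open}, the field $\tilde\ta'$ belongs to the set in the statement. Since $\delta$ is arbitrarily small, the set is dense.
\end{proof}

\subsection{Separation of subspaces from subspaces}

We first treat the case in which the subspaces of the second family are parallel.

\begin{lemma}
\label{L_second}
Let $|b|\le1$ and let $E,E'\subset X$ be bounded Borel sets such that $\tp_b(E)\cap\tp_b(E')=\emptyset$. For every $\eps>0$ the set
\[
\big\{\ta\in\FF:(\ta,b)\in\UU(F,E,E',\eps)\big\}
\]
is open and dense in $\FF$.
\end{lemma}

\begin{proof}
Again only density has to be proved. It suffices to approximate a simple field $\ta$ whose values $a_1,\dots,a_R\in\R^q$ are all different from $b$, since such fields are dense. Let $\delta>0$ be so small that each ball $B(a_r,\delta)$ lies in the unit ball and does not contain $b$.

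For every $r$ apply Lemma \ref{L_Nikodym} in $\R^q$ to $O=B(a_r-b,\delta)$, obtaining a negligible set $N^r$ and a Borel map $\tn^r$. Define
\[
\tilde\ta(z):=b+\tn^r(\tp_bz)\qquad\text{if }\ta(z)=a_r .
\]
Then $\tilde\ta\in\FF$ and $|\tilde\ta-\ta|<\delta$.

The set $\tilde N:=\tp_b^{-1}(\bigcup_rN^r)$ is negligible. Let $z\in E\setminus\tilde N$ and $z'\in E'\setminus\tilde N$, with $\ta(z)=a_r$. The points $x:=\tp_bz$ and $x':=\tp_bz'$ are distinct and lie outside $N^r$. By \eqref{E_F} and \eqref{E_Nikodym},
\[
F(z,\tilde\ta(z),z',b)=(x-x')\cdot\tn^r(x)\ne0 .
\]
We conclude by Point \eqref{Point_Lusin} of Lemma \ref{L_open}.
\end{proof}

Lemma \ref{L_first} provides the assumption on the projections which is needed in Lemma \ref{L_second}. This gives the main step of the construction.

\begin{proposition}
\label{P_dense}
For every admissible pair $(B,B')$ and every $\eps>0$, the set $\UU(F,B,B',\eps)$ is dense in $\FF\times\FF$.
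\end{proposition}

\begin{proof}
Let $\mathcal V,\mathcal V'\subset\FF$ be nonempty open sets. By Lemma \ref{L_first} and the density of simple fields, there is a simple field $\ta'\in\mathcal V'$ such that
\[
(0,\ta')\in\UU(G_1,B,B',\eps/2).
\]
Let $K\subset B$ and $K'\subset B'$ be separating sets, let $b_1,\dots,b_H$ be the values of $\ta'$, and put
\[
E'_h:=K'\cap\{\ta'=b_h\}.
\]
For $z\in K$ and $z'\in E'_h$ we have $\tp_{b_h}(z-z')\ne0$, that is,
\[
\tp_{b_h}(K)\cap\tp_{b_h}(E'_h)=\emptyset .
\]

A finite intersection of open dense sets is dense. Hence, by Lemma \ref{L_second}, there is $\ta\in\mathcal V$ such that
\[
(\ta,b_h)\in\UU\Big(F,K,E'_h,\frac{\eps}{2H}\Big)\qquad\text{for }h=1,\dots,H.
\]
Let $K_h\subset K$ and $K'_h\subset E'_h$ be the corresponding separating sets, with constants $\eta_h$. Define
\[
\hat K:=\bigcap_hK_h,\qquad\hat K':=\bigcup_hK'_h .
\]
Since $\ta'=b_h$ on $K'_h$, we have $|F(z,\ta(z),z',\ta'(z'))|\ge\min_h\eta_h$ on $\hat K\times\hat K'$. Moreover
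\[
\LL(B\setminus\hat K)+\LL(B'\setminus\hat K')<\frac\eps2+\sum_{h=1}^H\big(\LL(K\setminus K_h)+\LL(E'_h\setminus K'_h)\big)<\eps .
\]
Thus $(\ta,\ta')\in\UU(F,B,B',\eps)\cap(\mathcal V\times\mathcal V')$.
\end{proof}

\subsection{Proof of Theorem \ref{T_field}}

Let
\[
G_2(z,a,z',a'):=(a-a')\cdot e_1 .
\]
The set $\UU(G_2,B,B',\eps)$ is dense in $\FF\times\FF$, because it contains all pairs of simple fields whose first components have disjoint ranges.

For $G\in\{F,G_2\}$, an admissible pair $(B,B')$ and $n\in\N$, consider
\[
\mathcal W(G,B,B',n):=\big\{\ta\in\FF:(\ta,\ta)\in\UU(G,B,B',2^{-n})\big\}.
\]
This set is open by Lemma \ref{L_open}, and we claim that it is dense. Given $\bar\ta\in\FF$, Proposition \ref{P_dense} or the previous observation provides $(\ta,\ta')\in\UU(G,B,B',2^{-n})$ arbitrarily close to $(\bar\ta,\bar\ta)$. Since $B\cap B'=\emptyset$, the field equal to $\ta'$ on $B'$ and to $\ta$ elsewhere belongs to $\mathcal W(G,B,B',n)$. Its distance from $\bar\ta$ is at most $\mathtt d(\ta,\bar\ta)+\mathtt d(\ta',\bar\ta)$, and the claim follows.

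By Baire's theorem there is a field $\ta$ which belongs to all of these countably many sets. Fix a Borel representative of it. For given $G,B,B'$, let $K_n,K'_n$ be separating sets for $(\ta,\ta)$ with $\eps=2^{-n}$. By the Borel--Cantelli lemma the Borel set
\[
N(G,B,B'):=\limsup_{n\to\infty}\big((B\setminus K_n)\cup(B'\setminus K'_n)\big)
\]
is negligible. Let $E$ be the complement of the union of all the sets $N(G,B,B')$.

Let $z,z'\in E$ be distinct, and choose by Lemma \ref{L_admissible} an admissible pair with $z\in B$, $z'\in B'$. For each $G\in\{F,G_2\}$ we have $z\in K_n$ and $z'\in K'_n$ when $n$ is large, and therefore
\[
G(z,\ta(z),z',\ta(z'))\ne0 .
\]
For $G=F$ this gives Point \eqref{Point_field_disjoint}, by Lemma \ref{L_incidence}. For $G=G_2$ it is Point \eqref{Point_field_injective}. \qed

\section{Proof of Theorem \ref{T_main}}
\label{S_proof}

\emph{Point \eqref{Point_dirac}.} Here $k:=d-q$ satisfies $1\le k\le\dim\Alt(q)$; in particular $q\ge2$. Let $\ta$ and $\bar E\subset X$ be the field and the set given by Theorem \ref{T_field}. Choose a $k$-dimensional linear subspace $W\subset\Alt(q)$ and identify $\R^d$ with $W\times\R^q$. By Fubini's theorem there is $M_0\in\Alt(q)$ such that, with $z_0:=(M_0,0)$, the Borel set
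\[
E:=\big\{z\in W\times\R^q:z_0+z\in\bar E\big\}
\]
is conegligible in $W\times\R^q$. For $z\in E$ define
\begin{equation}
\label{E_final_planes}
P_z:=z+\big\{(M,M\ta(z_0+z)):M\in W\big\}.
\end{equation}
This is a $k$-dimensional affine subspace containing $z$, and it depends on $z$ in a Borel way. Since
\[
z_0+P_z\subset P\big(z_0+z,\ta(z_0+z)\big),
\]
the subspaces of distinct points of $E$ are disjoint. The fibers of $z\mapsto P_z$ are thus single points, and the conditional probabilities are Dirac masses by \eqref{E_disint}.

\emph{Point \eqref{Point_regular}.} Every $\HH^s$-negligible Borel set is $s$-thin, so this follows from Proposition \ref{P_conditional}.

\emph{Point \eqref{Point_sharp}.} For $q=1$ take a family of parallel hyperplanes. For $q\ge2$ identify $\R^d$ with $X\times\R^s$ and set
\[
Z:=\bar E\times\R^s,\qquad P_{(z,w)}:=P(z,\ta(z))\times\R^s .
\]
This is an affine partition of codimension $q$, and its cells are the $s$-dimensional affine subspaces $\{z\}\times\R^s$, $z\in\bar E$. \qed

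\medskip

In the rest of the section, when $s\le0$ we keep the notation of the proof of Point \eqref{Point_dirac}. We also fix a basis $M_1,\dots,M_k$ of $W$, so that the vectors
\begin{equation}
\label{E_frame}
\tv_i(z):=\big(M_i,M_i\ta(z_0+z)\big),\qquad i=1,\dots,k,
\end{equation}
form a basis of the direction of $P_z$.

\subsection{Transport maps along the partition}

\begin{proof}[Proof of Corollary \ref{C_maps}]
Assume $s>0$. Disintegrate $\pi$ w.r.t.\ the map $(z,z')\mapsto P_z$, and let $\nu_P$ be the second marginals of its conditional probabilities. Then $\nu=\int\nu_P\,m(dP)$, and $\nu_P(P)=1$ for $m$-a.e.\ $P$. Fix a Borel isomorphism $\iota:\R^d\to[0,1]$ and define the Borel functions
\[
u(z):=\mu_{P_z}\big(\{\iota\le\iota(z)\}\big),\qquad g(P,t):=\min\big\{r\in[0,1]:\nu_P(\{\iota\le r\})\ge t\big\}.
\]
For $m$-a.e.\ $P$ the measure $\mu_P$ has no atoms, so $u_\sharp\mu_P$ is the uniform measure on $[0,1]$. The quantile function $g(P,\cdot)$ maps the uniform measure to $\iota_\sharp\nu_P$. Hence
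\[
\tT(z):=\iota^{-1}\big(g(P_z,u(z))\big)
\]
satisfies $\tT_\sharp\mu_P=\nu_P$ for $m$-a.e.\ $P$. Consequently $\tT_\sharp\mu=\nu$, and $\tT(z)\in P_z$ for $\mu$-a.e.\ $z$.

Assume now $s\le0$, and consider the partition \eqref{E_final_planes}. Take any probability measure $\mu\ll\LL^d$, let $\tT^\pm(z):=z\pm\tv_1(z)$ for $z\in E$, and let $\pi$ be the average of the two plans induced by $\tT^+$ and $\tT^-$. The maps $\tT^\pm$ are injective and have disjoint images; by Theorem \ref{T_selection} they send Borel sets to Borel sets.

Suppose that $\tT_\sharp\mu=\nu$ and $\tT(z)\in P_z$ for $\mu$-a.e.\ $z$, and put $A^\pm:=\{z\in E:\tT(z)=\tT^\pm(z)\}$. Since the subspaces are disjoint, $\tT^{-1}(\tT^\pm(A))=A\cap A^\pm$ up to a $\mu$-negligible set, for every Borel set $A\subset E$. Therefore
\[
\mu(A\cap A^\pm)=\nu(\tT^\pm(A))=\frac{\mu(A)}2 .
\]
The choice $A=E$ gives $\mu(A^+)=1/2$, while $A=A^+$ gives $\mu(A^+)=0$, a contradiction.
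\end{proof}

\subsection{Simplices and the projective case}

\begin{proof}[Proof of Corollary \ref{C_geometric}]
Set $q:=d-k$.

\emph{Point \eqref{Point_simplices}.} By Lusin's theorem the vectors \eqref{E_frame} are continuous on a compact set $K\subset E$ of positive measure. For $z\in K$, the simplex with vertices $z,z+\tv_1(z),\dots,z+\tv_k(z)$ lies in $P_z$, so these simplices are pairwise disjoint. Their union and the set of their vertices are compact by continuity, and the latter contains $K$.

\emph{Point \eqref{Point_projective}.} If $2k\ge d$, any two $k$-dimensional projective subspaces of $\mathbb{RP}^d$ meet. If $2k<d$, then $k\le q-1\le\binom q2$, and in \eqref{E_final_planes} we can choose
\[
W:=\big\{e_1u^{\mathsf T}-ue_1^{\mathsf T}:u\in\mathrm{span}\{e_2,\dots,e_{k+1}\}\big\}.
\]
Let $z,z'\in E$ be distinct and put $b:=\ta(z_0+z)-\ta(z_0+z')$. A vector belonging to the directions of both $P_z$ and $P_{z'}$ corresponds to a matrix $M=e_1u^{\mathsf T}-ue_1^{\mathsf T}\in W$ with
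\[
0=Mb=(u\cdot b)\,e_1-(b\cdot e_1)\,u .
\]
Here $u$ is orthogonal to $e_1$, and $b\cdot e_1\ne0$ by Point \eqref{Point_field_injective} of Theorem \ref{T_field}. Hence $u=0$. Thus $P_z$ and $P_{z'}$ have no common point at infinity, and their closures in $\mathbb{RP}^d$ are disjoint.
\end{proof}

\appendix

\section{Measurable selections and Nikodym sets}
\label{A_tools}

\subsection{Measurable selections}

The first statement below is the Jankov--von Neumann theorem, combined with the universal measurability of analytic sets; the second is the Lusin--Souslin theorem. See \cite[Theorems 18.1, 21.10 and 15.1]{Kec}.

\begin{theorem}
\label{T_selection}
Let $Y,Y'$ be Polish spaces.
\begin{enumerate}
\item Let $\Sigma\subset Y\times Y'$ be Borel and let $m$ be a $\sigma$-finite Borel measure on $Y$. The projection of $\Sigma$ on $Y$ is the union of an $m$-negligible set and a Borel set $D$, and there is a Borel map $D\to Y'$ whose graph is contained in $\Sigma$.
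\item The image of a Borel subset of $Y$ under an injective Borel map into $Y'$ is Borel.
\end{enumerate}
\end{theorem}

\subsection{Nikodym sets with prescribed normals}

The next theorem goes back to Nikodym \cite{Nik} and Davies \cite{Dav} in the plane, and is due to Falconer \cite{Fal} in general. Another proof is given in \cite[Section 5]{CCHK}.

\begin{theorem}
\label{T_Falconer}
For every $\ell\ge2$ there is a negligible set $N_0\subset\R^\ell$ such that each $x\in\R^\ell$ lies on a hyperplane $H$ with $H\setminus\{x\}\subset N_0$.
\end{theorem}

We use it in the following form.

\begin{lemma}
\label{L_Nikodym}
Let $\ell\ge2$ and let $O\subset\R^\ell\setminus\{0\}$ be open and nonempty. There are a negligible Borel set $N\subset\R^\ell$ and a Borel map $\tn:\R^\ell\to O$ such that
\begin{equation}
\label{E_Nikodym}
(x-x')\cdot\tn(x)\ne0\qquad\text{for all distinct }x,x'\in\R^\ell\setminus N.
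\end{equation}
\end{lemma}

\begin{proof}
After enlarging the set $N_0$ of Theorem \ref{T_Falconer}, we may assume that it is a countable intersection of open sets $U_i$. The set
\[
\Sigma:=\big\{(x,n)\in\R^\ell\times\mathbb S^{\ell-1}:x+w\in N_0\text{ for all }w\perp n,\ w\ne0\big\}
\]
is Borel, being the intersection over $i$ and $j$ of the open sets
\[
\big\{(x,n):x+w\in U_i\text{ for all }w\perp n\text{ with }1/j\le|w|\le j\big\}.
\]
Its projection on the first factor is $\R^\ell$. By Theorem \ref{T_selection} there is a Borel map $\bar\tn$, defined on a conegligible Borel set, whose graph lies in $\Sigma$.

Choose a ball $B(n_*,\rho)\subset O$. The sphere is covered by finitely many balls of radius $\rho/|n_*|$ centered on it, so $\bar\tn$ maps some Borel set $A$ of positive measure into one of them. Rotating $N_0$, $A$ and $\bar\tn$ simultaneously, we may assume that the center of this ball is $n_*/|n_*|$. Then $|n_*|\bar\tn$ maps $A$ into $O$.

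Let $\{r_h\}_{h\in\N}$ be an enumeration of $\Q^\ell$. By the Lebesgue density theorem the set $A':=\bigcup_h(A+r_h)$ is conegligible. For $x\in A'$ let $h$ be the first index such that $x\in A+r_h$, and set
\[
\tn(x):=|n_*|\,\bar\tn(x-r_h).
\]
Outside $A'$ set $\tn:=n_*$. Finally, let
\[
N:=(\R^\ell\setminus A')\cup\bigcup_h(N_0+r_h).
\]
If $x\notin N$, $x'\ne x$ and $(x-x')\cdot\tn(x)=0$, then the definition of $\Sigma$ gives $x'-r_h\in N_0$ for the index $h$ associated with $x$. Hence $x'\in N$, which proves \eqref{E_Nikodym}.
\end{proof}

\end{document}
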